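\documentclass[twocolumn]{IEEEtran}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\tg}{\tilde g}
\newcommand{\tC}{\widetilde C}
\DeclareMathOperator{\Hom}{Hom}

\title{The Brill-Noether Existence Theorem for Curves with Arbitrary Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The existence theorem of Kempf and Kleiman-Laksov is extended to all integral projective curves, smoothable or not, in every characteristic. A curve of arithmetic genus $g$ is shown to carry a torsion-free sheaf of rank one and degree $d$ with $r+1$ independent sections whenever $(r+1)(g-d+r)\leq g$, and the classical lower bound on the dimension of the locus of these sheaves is proved as well. In particular, the gonality is at most $\lfloor (g+3)/2\rfloor$. The proof rests on dimension counts in the space of gaps of an arbitrary singularity. An upper bound on the Feng-Rao numbers is deduced.
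\end{abstract}

\section{Introduction}

The Brill-Noether locus $W^r_d$ of a smooth projective curve of genus $g$ is the variety of its line bundles of degree $d$ having at least $r+1$ independent sections. These loci govern the maps from the curve to projective spaces. The least degrees for which they are nonempty form the gonality sequence \cite{LaMa}, which is used in coding theory to bound generalized Hamming weights \cite{Munuera}. The existence theorem of Kempf \cite{Kempf} and Kleiman and Laksov \cite{KlLa,KlLa2} says that if $g-d+r\geq0$ and the number
\[
\rho=g-(r+1)(g-d+r)
\]
is nonnegative, then $W^r_d$ is nonempty and has dimension at least $\rho$. A proof based on ample vector bundles is given in \cite{FuLa}. Griffiths and Harris \cite{GrHa} showed that the theorem is sharp for general curves.

On an integral curve with singularities, line bundles are replaced by torsion-free sheaves of rank one, which are parametrized by the compactified Jacobian \cite{AlKl}. Clifford's theorem holds in this generality \cite{EKS}. Brill-Noether loci have been studied for nodal curves in \cite{Kleiman76,Bhosle}, for cuspidal curves in \cite{EiHa,CoMa}, and for curves on certain surfaces in \cite{Gomez}. See also \cite{Ballico}. If the curve is smoothable, for instance if its singularities are planar, the existence theorem follows from the smooth case by specialization. However, many curves are not smoothable \cite{Pinkham,Mumford75,Buchweitz,Stevens}. To our knowledge the existence theorem has been open for them, even for $r=1$. Bounds on the gonality have been obtained for particular classes, such as non-Gorenstein curves of genus five \cite{FeMa} and, recently, unicuspidal monomial curves \cite{monomial}.

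Here we prove the existence theorem, together with the bound on the dimension, for every integral projective curve over an algebraically closed field (Theorem~\ref{t:main}). The classical upper bounds on the gonality sequence and the Clifford index follow (Corollary~\ref{c:gonality}). The difficulty is that the compactified Jacobian of a curve with a nonplanar singularity is reducible \cite{Rego,KlKl}, and the component containing the line bundles can miss the Brill-Noether locus. So one has to find a suitable component, and our choice depends on $r$ and $d$.

Our question is related to the work of Bras-Amor\'os, Lee, and Vico-Oton \cite{BLV} on the Feng-Rao numbers of a numerical semigroup \cite{FaMu}. They bound these numbers from below by means of two counts. One concerns the complement of an ideal and rests on the number of gaps below a given element. The other concerns runs of consecutive gaps. Their proof splits into cases according to which count is effective. The Feng-Rao numbers form the gonality sequence of a monomial curve (Lemma~\ref{l:fengrao}), so their bound is a nonexistence statement in Brill-Noether theory. To prove existence we use dimensions of determinantal varieties in the space of gaps of an arbitrary singularity, which resemble their counts in the monomial case. When one of these dimensions is large it provides a large family of non-free modules, and when all of them are small the free modules suffice (Theorem~\ref{t:local}).

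The passage from modules to sheaves uses the description of sheaves by subspaces of a finite algebra \cite{Rego}, Schubert calculus as in \cite{Kleiman76,EiHa}, and the Chern class computation of \cite{Kempf,KlLa}. In the last section we work out the cases of the construction for two singularities and we return to the Feng-Rao numbers.

\section{The gaps of a singularity}\label{s:local}

Throughout, $k$ is an algebraically closed field of any characteristic. Let $S$ be a finite product of algebras of the form $k[t]/(t^n)$, let $S^*$ be its group of units, and let $R$ be a subalgebra of $S$. In the application $R$ will be the structure sheaf of a curve and $S$ that of its normalization, both taken modulo the conductor. Notice that $S$ has finitely many ideals. By a {\it submodule} we mean an $R$-submodule of $S$. We call $Y_0=S/R$ the {\it space of gaps} and we put $\delta=\dim Y_0$.

For an ideal $\fa$ of $S$ let
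\[
h(\fa)=\dim R/(R\cap\fa),\qquad \gamma(\fa)=\dim S/(R+\fa).
\]
If $M$ is a submodule containing $R$, $Y=S/M$, and $U$ is a linear subspace of $R$, consider the closed sets
\[
Z_i(U,Y)=\{y\in Y:\dim Uy\leq i\}.
\]
They decrease when $U$ grows, and $Z_0(U,Y)=\{0\}$ if $1\in U$.

\begin{remark}
Let $\Lambda=\{\lambda_0=0<\lambda_1<\dots\}$ be a numerical semigroup with conductor $c$, let $S=k[t]/(t^c)$, and let $R$ be spanned by the monomials $t^{\lambda_i}$. For $\fa=(t^{\lambda_i})$ with $\lambda_i\leq c$ we have $h(\fa)=i$, and $\gamma(\fa)$ is the number of gaps below $\lambda_i$. If $y\in Y_0$ is the class of $t^x$, then $\dim Ry$ is the size of the complement in $\Lambda$ of the ideal $\{\lambda\in\Lambda:\lambda+x\in\Lambda\}$, called its difference in \cite{BLV}. If $U$ is spanned by $1,t^m,\dots,t^{im}$ with $0<m\in\Lambda$, then $\dim Z_i(U,Y_0)=n_1+\dots+n_i$, where $n_\ell$ counts the maximal runs $x,x+m,x+2m,\dots$ of at least $\ell$ gaps. The runs in \cite{BLV} have step $1$ instead of $m$.
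\end{remark}

In this section we fix integers $a,b$ with
\[
1\leq a\leq b,\qquad \eps=\delta-ab\geq0.
\]

\subsection{Upper bounds for the dimension of $Z_i$}

In this subsection we assume that
\begin{equation}\label{eq:few}
\gamma(\fa)<(a-1)h(\fa)+b+\eps\quad\text{for all ideals }\fa\text{ of }S.
\end{equation}
For $\fa=0$ this reads $(a-1)b<(a-1)\dim R$. Hence $a\geq2$ and $\dim R>a$.

We say that a subspace $U\subseteq R$ is {\it transversal} if $1\in U$ and, for every ideal $\fa$ of $S$, the image of $U$ in $R/(R\cap\fa)$ has dimension $\min\{\dim U,h(\fa)\}$. The line $k\cdot1$ is transversal. If $U\neq R$ is transversal, then so is $U+ku$, provided that $u\in R$ avoids those subspaces $U+(R\cap\fa)$ that are different from $R$. These are finitely many and $k$ is infinite. So there are chains $U_1\subset\dots\subset U_a$ of transversal subspaces with $\dim U_e=e$.

\begin{lemma}\label{l:first}
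Assume \eqref{eq:few}. Let $M\supseteq R$ be a submodule and let $U$ be transversal of dimension $i+1$. Then
\[
\dim Z_i(U,S/M)\leq(a-1)i+b+\eps-1.
\]
\end{lemma}

\begin{IEEEproof}
An element lies in $Z_i(U,S/M)$ if and only if it is killed by a nonzero $s\in U$. Group these $s$ according to the ideal $\fa=sS$. Since $U\cap\fa\neq0$, transversality gives $h(\fa)\leq i$ and $\dim(U\cap\fa)=i+1-h(\fa)$. So the lines $ks$ with $sS=\fa$ depend on at most $i-h(\fa)$ parameters. The kernel of $s$ on $S/M$ has the same dimension as its cokernel $S/(M+\fa)$, which is at most $\gamma(\fa)$. By \eqref{eq:few}, the union of these kernels has dimension at most
\[
i-h(\fa)+(a-1)h(\fa)+b+\eps-1.
\]
The lemma follows because $a\geq2$, $h(\fa)\leq i$, and there are finitely many ideals $\fa$.
\end{IEEEproof}

Enlarging $U$ improves this bound, unless too many elements of $Y_0$ generate small modules.

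\begin{lemma}\label{l:second}
Assume \eqref{eq:few}, and assume that $\dim Z_i(R,Y_0)\leq ib+\eps$ for $1\leq i<a$. Then there is a subspace $U\subseteq R$ of dimension $a$ such that
\[
\dim Z_i(U,Y_0)\leq ib+\eps\quad\text{for }0\leq i<a.
\]
\end{lemma}

\begin{IEEEproof}
We omit $Y_0$ from the notation. We construct transversal subspaces $U_e$ of dimension $e=1,\dots,a$ such that
\begin{equation}\label{eq:induction}
\dim Z_i(U_e)\leq ib+\eps+a-e\quad\text{for }0\leq i<e.
\end{equation}
The case $i=0$ is automatic, so we can start with $U_1=k\cdot1$.

Suppose that $U_e$ is given and $e<a$. Let $1\leq i<e$ and let $Z$ be an irreducible component of $Z_i(U_e)$. If $Z$ is contained in $Z_i(R)$ or in $Z_{i-1}(U_e)$, then the hypothesis or \eqref{eq:induction} already gives $\dim Z\leq ib+\eps+a-e-1$. Otherwise, since $Z$ is irreducible, it contains a point $y$ with
\[
\dim U_ey=i<\dim Ry.
\]
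Then $\{u\in R:uy\in U_ey\}$ is a proper subspace of $R$. For $u$ outside it we have $y\notin Z_i(U_e+ku)$, and so $Z\cap Z_i(U_e+ku)$ has smaller dimension than $Z$.

There are finitely many pairs $(i,Z)$. Choose $u$ outside all the corresponding subspaces and such that $U_{e+1}=U_e+ku$ is transversal of dimension $e+1$. Then \eqref{eq:induction} holds for $U_{e+1}$ and $i<e$. For $i=e$ it follows from Lemma~\ref{l:first}, because
\begin{multline*}
(eb+\eps+a-e-1)-\big((a-1)e+b+\eps-1\big)\\=(e-1)(b-a)\geq0.
\end{multline*}
Finally take $U=U_a$.
\end{IEEEproof}

\subsection{Submodules with enough deformations}

From here on \eqref{eq:few} is no longer assumed. The next lemma is a standard dimension count. When $U$ is spanned by powers of one element, its hypothesis corresponds to the inequalities in Rosenbrock's theorem on controllability indices \cite{Rosenbrock}.

\begin{lemma}\label{l:general}
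Let $M\supseteq R$ be a submodule, $Y=S/M$, and let $U\subseteq R$ have dimension $e$. Suppose that $Z_i(U,Y)$ has codimension at least $(e-i)b$ in $Y$ for $0\leq i<e$. Then, for a general linear map $\psi:Y\to k^b$, the map
\[
Y\to\Hom(U,k^b),\qquad y\mapsto\big(u\mapsto\psi(uy)\big)
\]
is surjective.
\end{lemma}

\begin{IEEEproof}
Consider the pairs $(y,\psi)$ with $\psi(Uy)=0$. For $0\leq i\leq e$, the elements $y$ with $\dim Uy=i$ have codimension at least $(e-i)b$, and each of them imposes $ib$ linear conditions on $\psi$. So the set of pairs has codimension at least $eb$ in $Y\times\Hom(Y,k^b)$. Its fiber over $\psi$ is the kernel of the map in the statement. For general $\psi$ this kernel therefore has codimension at least $eb$.
\end{IEEEproof}

Let $G_n$ be the Grassmannian of subspaces of codimension $n$ in $S$. Its tangent space at $M$ is $\Hom(M,S/M)$. Recall how the differential of a morphism $\mu:X\to G_n$ is computed. If $s:X\to S$ is a morphism with $s(x)\in\mu(x)$ for all $x$ in the variety $X$, then for $v\in T_xX$
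\begin{equation}\label{eq:differential}
d\mu_x(v)\big(s(x)\big)=ds_x(v)\bmod\mu(x).
\end{equation}

\begin{theorem}\label{t:local}
Let $1\leq a\leq b$ and $ab\leq\delta$. There exist an integer $n$, a smooth irreducible variety $X$, a morphism $\mu:X\to G_n$ whose values are submodules, and a point $x\in X$, with the following properties, where $M=\mu(x)$.
\begin{enumerate}
\item The rank of $d\mu_x$ is at least $\delta$.
\item There are $s_1,\dots,s_a\in M$ and a linear map $\psi:S/M\to k^b$ such that the map
\[
T_xX\to(k^b)^a,\qquad v\mapsto\big(\psi(d\mu_x(v)(s_j))\big)_{j}
\]
is surjective.
\end{enumerate}
\end{theorem}

\begin{IEEEproof}
We first describe a construction that depends on an integer $p$ with $0\leq p<a$ and on an irreducible closed subvariety $B\subseteq S$. Let $X'\subseteq B^p$ be the dense open set of smooth points $(\beta_1,\dots,\beta_p)$ at which $R+R\beta_1+\dots+R\beta_p$ has maximal dimension. Put $X=S^*\times X'$ and
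\[
\mu(w,\beta_1,\dots,\beta_p)=w(R+R\beta_1+\dots+R\beta_p).
\]
Take any point $x=(1,\beta_1,\dots,\beta_p)$ of $X$. Let $M=\mu(x)$ and $Y=S/M$, and let $T_l$ be the image in $Y$ of the tangent space $T_{\beta_l}B\subseteq S$. We claim that the next three conditions suffice.
\begin{itemize}
\item[(A)] $\dim T_l\geq b$ for $l=1,\dots,p$.
\item[(B)] For some $U\subseteq R$ of dimension $a-p$, the codimension of $Z_i(U,Y)$ is at least $(a-p-i)b$ for $0\leq i<a-p$.
\item[(C)] $\dim Y+\dim T_1+\dots+\dim T_p\geq\delta$.
\end{itemize}
Indeed, let $v=(\dot w,\dot\beta_1,\dots,\dot\beta_p)\in T_xX$, where $\dot w\in S$ is arbitrary. By \eqref{eq:differential}, $d\mu_x(v)$ sends $u\in R$ to the class of $u\dot w$, and it sends $\beta_l$ to the class of $\beta_l\dot w+\dot\beta_l$. Evaluating at $1,\beta_1,\dots,\beta_p$ we see that (C) implies 1). For 2), let $s_1,\dots,s_a$ consist of a basis of $U$ followed by $\beta_1,\dots,\beta_p$, and let $\psi$ be general. By (B) and Lemma~\ref{l:general}, the first $a-p$ components can be prescribed by choosing $\dot w$. By (A) we have $\psi(T_l)=k^b$, so the other components can then be prescribed by choosing $\dot\beta_1,\dots,\dot\beta_p$. This proves the claim. It remains to choose $p$ and $B$.

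{\it Case 1: Condition \eqref{eq:few} fails for some $\fa$.} Take $p=a-1$ and $B=S$. The image of $R\beta_l$ in $S/\fa$ has dimension at most $h(\fa)$. Hence
\[
\dim Y\geq\gamma(\fa)-(a-1)h(\fa)\geq b+\eps.
\]
Since $T_l=Y$, condition (A) holds, and (B) holds with $U=k\cdot1$. Condition (C) holds because $a(b+\eps)\geq\delta$.

{\it Case 2: Condition \eqref{eq:few} holds and $\dim Z_p(R,Y_0)>pb+\eps$ for some $p$ with $1\leq p<a$.} Take this $p$, and let $B$ be the preimage in $S$ of a component of $Z_p(R,Y_0)$ of maximal dimension. Each $\beta_l$ generates a module of dimension at most $p$ in $Y_0$, so $\dim M/R\leq p^2$. As $1\leq p\leq b-1$,
\[
\dim T_l\geq pb+1-p^2=b+(p-1)(b-p-1)\geq b.
\]
This is (A), and (C) follows from $\dim Y\geq\delta-p^2\geq\delta-pb$. For (B), take a chain of transversal subspaces and let $U=U_{a-p}$. If $0\leq i<a-p$ then $Z_i(U,Y)\subseteq Z_i(U_{i+1},Y)$. By Lemma~\ref{l:first} its codimension is at least
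\begin{multline*}
ab-p^2-(a-1)i-b+1\\
=(a-p-i)b+(p-1)(b-p-1)+i(b-a+1),
\end{multline*}
and the last two terms are nonnegative.

{\it Case 3: Condition \eqref{eq:few} holds and $\dim Z_i(R,Y_0)\leq ib+\eps$ for $1\leq i<a$.} Take $p=0$, so that $M=R$ and $Y=Y_0$. Condition (A) is empty and (C) is an equality. Since $\dim Y_0=ab+\eps$, condition (B) is Lemma~\ref{l:second}.
\end{IEEEproof}

\section{A lower bound on the dimension of the Brill-Noether loci}

\subsection{Schubert classes}

For a partition $\alpha$ with at most $a$ parts and a series $c=1+c_1+c_2+\cdots$, put
\[
\sigma_\alpha(c)=\det(c_{\alpha_i+j-i})_{1\leq i,j\leq a}.
\]
When $c$ is the total Chern class of a bundle $Q$ we write $\sigma_\alpha(Q)$. If $Q$ is globally generated, then $\sigma_\alpha(Q)$ takes effective cycles to classes of effective cycles \cite[Example 12.1.7]{Fulton}. Let $(b^a)$ be the partition with $a$ parts equal to $b$. For a class $z$ of degree one,
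\begin{equation}\label{eq:expansion}
\sigma_{(b^a)}(c\,e^z)=\sum_{\alpha\subseteq(b^a)}\frac{f_\alpha}{(ab-|\alpha|)!}\,z^{ab-|\alpha|}\sigma_\alpha(c),
\end{equation}
where $f_\alpha>0$ is the number of standard tableaux of the skew shape $(b^a)/\alpha$. This is the expansion of a Schur function in two sets of variables, followed by the exponential specialization of one of them \cite[Sections 7.15 and 7.16]{Stanley}.

Let $Q$ be the universal quotient bundle on $G_n$. The submodules form a closed subset of $G_n$. Its irreducible components, for all $n$, will be called the {\it components} of the pair $R\subseteq S$. They are invariant under $S^*$ because this group is connected. For a component $\Sigma$ define
\[
\deg_\alpha\Sigma=\int_\Sigma\sigma_\alpha(Q)\,c_1(Q)^{\dim\Sigma-|\alpha|}\geq0,
\]
with $\deg_\alpha\Sigma=0$ if $|\alpha|>\dim\Sigma$. The proof of the next lemma is the usual tangent space test for the nonvanishing of a Schubert intersection, as in \cite{Belkale}.

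\begin{lemma}\label{l:schubert}
If $1\leq a\leq b$ and $ab\leq\delta$, then there is a component $\Sigma$ with $\dim\Sigma\geq\delta$ and $\deg_{(b^a)}\Sigma>0$.
\end{lemma}

\begin{IEEEproof}
Take the data of Theorem~\ref{t:local} and a component $\Sigma$ containing $\mu(X)$. Since $X$ is smooth, $\dim\Sigma$ is at least the rank of $d\mu_x$, and hence at least $\delta$.

By property 2), the elements $s_j$ span a space $V$ of dimension $a$, and $\psi$ is surjective. Write $S=M\oplus H'\oplus H''$, where $H'$ maps onto $\ker\psi$. Then $\dim H'=n-b$ and $\psi$ identifies $H''$ with $k^b$. Put $H=H'\oplus V$ and let $\phi_0:H\to S$ be the inclusion. For $(x',\phi)$ near $(x,\phi_0)$ in $X\times\H om(H,S)$, the composition
\[
H\xrightarrow{\ \phi\ }S\to S/\mu(x')\cong H'\oplus H''
\]
is a block matrix $(A_{ij})_{1\leq i,j\leq2}$. At $(x,\phi_0)$ the block $A_{11}$ is the identity and the other blocks vanish. So, near this point, the kernel of the composition has dimension at least $a$ exactly when
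\[
A_{22}-A_{21}A_{11}^{-1}A_{12}=0.
\]
These are $ab$ equations. Their differential along $T_xX$ is that of $A_{22}$, which up to sign is the surjective map in property 2). Hence their zero scheme is smooth over $\Hom(H,S)$ at $(x,\phi_0)$, and its projection contains a dense open set.

Thus, for a general subspace $K\subseteq S$ of dimension $n+a-b$, the Schubert variety $\{M'\in G_n:\dim(M'\cap K)\geq a\}$ meets $\Sigma$. This variety has class $\sigma_{(b^a)}(Q)$. By Kleiman's theorem \cite[Theorem 2(i)]{Kleiman74}, which holds in any characteristic, the intersection is proper for general $K$. So $\sigma_{(b^a)}(Q)\cap[\Sigma]$ is the class of a nonzero effective cycle. Since $c_1(Q)$ is ample, its degree is positive.
\end{IEEEproof}

To account for the genus of the normalization, we apply this lemma after adding auxiliary nodes to the pair $R\subseteq S$. In the next statement $S$ may be zero.

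\begin{lemma}\label{l:nodes}
Let $\tg\geq0$ be an integer, and suppose that $1\leq a\leq b$ and $ab\leq\delta+\tg$. Then there are a component $\Sigma$ with $\dim\Sigma\geq\delta$ and a partition $\alpha\subseteq(b^a)$ such that $|\alpha|\geq ab-\tg$ and $\deg_\alpha\Sigma>0$.
\end{lemma}

\begin{IEEEproof}
Consider the pair
\[
R'=R\times k^{\tg}\ \subseteq\ S'=S\times(k\times k)^{\tg},
\]
where each factor $k$ is embedded diagonally. We have $\dim S'/R'=\delta+\tg$. By Lemma~\ref{l:schubert}, this pair has a component $\Sigma'$ with $\dim\Sigma'\geq\delta+\tg$ and $\deg_{(b^a)}\Sigma'>0$.

An $R'$-submodule of $S'$ is the product of a submodule of $S$ and $\tg$ arbitrary subspaces of $k^2$. Hence $\Sigma'=\Sigma\times(\mathbb P^1)^j$ for a component $\Sigma$ of $R\subseteq S$ and some $j\leq\tg$. In particular $\dim\Sigma\geq\delta$. Let $z_1,\dots,z_j$ be the classes of a point on the factors $\mathbb P^1$, and let $z$ be their sum. Since $z_l^2=0$, the universal quotient on $\Sigma'$ has total Chern class $c(Q)\prod_l(1+z_l)=c(Q)e^z$, and $z^{j+1}=0$. By \eqref{eq:expansion}, $\deg_{(b^a)}\Sigma'$ is a linear combination of the numbers $\deg_\alpha\Sigma$ with $\alpha\subseteq(b^a)$ and $ab-|\alpha|\leq j$. So one of them is nonzero.
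\end{IEEEproof}

\subsection{From submodules to sheaves}\label{s:sheaves}

Let $C$ be an integral projective curve over $k$ of arithmetic genus $g$. The degree of a torsion-free sheaf $F$ of rank one is $\chi(F)+g-1$. The sheaves of degree $d$ are parametrized by a projective scheme $\overline J^d$ \cite{AlKl}, and we consider the closed subset
\[
\overline W^r_d(C)=\{F\in\overline J^d:h^0(F)\geq r+1\}.
\]

Let $\nu:\tC\to C$ be the normalization and let $\tg$ be its genus. Let $\mathfrak c$ be the conductor and $\Gamma$ the divisor that it defines on $\tC$. The algebras
\[
R=H^0(\mathcal O_C/\mathfrak c)\ \subseteq\ S=H^0(\mathcal O_\Gamma)
\]
are as in Section~\ref{s:local}, and $g=\tg+\delta$. For a line bundle $L$ on $\tC$ and an $R$-submodule $M\subseteq L|_\Gamma$ of codimension $n$, the sheaf
\[
F(L,M)=\ker\big(\nu_*L\to L|_\Gamma/M\big)
\]
is torsion-free of rank one, and $\chi(F(L,M))=\chi(L)-n$.

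Fix a component $\Sigma\subseteq G_n$ and an integer $e$. Let $J=\operatorname{Pic}^e(\tC)$ and let $\theta$ be its theta class, so that $\int_J\theta^{\tg}=\tg!$. Choose a Poincar\'e bundle $\mathcal L$ on $\tC\times J$ whose restrictions to the subvarieties $\{\mathrm{point}\}\times J$ are algebraically trivial. Let $\mathcal E$ be the direct image on $J$ of $\mathcal L|_{\Gamma\times J}$. It is an iterated extension of algebraically trivial line bundles. It is also Zariski locally free of rank one over $S\otimes\mathcal O_J$, so its transition functions take values in $S^*$.

Since $\Sigma$ is invariant under $S^*$, it defines a closed subvariety $P$ of the Grassmann bundle of $\mathcal E$, and $\pi:P\to J$ is a locally trivial fibration with fiber $\Sigma$. Thus $P$ is an irreducible projective variety of dimension $\tg+\dim\Sigma$ whose points are pairs $(L,M)$. We still write $Q$ for the universal quotient of $\pi^*\mathcal E$, and $\theta$ for $\pi^*\theta$.

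\begin{lemma}\label{l:finite}
The map $(L,M)\mapsto F(L,M)$ is a morphism from $P$ to $\overline J^{e+\delta-n}$ with finite fibers.
\end{lemma}

\begin{IEEEproof}
The bundle $Q$ is a module over $R\otimes\mathcal O_P$, so it can be regarded as a sheaf on $C\times P$. The surjection onto $Q$ from the direct image of the pullback of $\mathcal L$ is a map between sheaves that are flat over $P$. Hence its kernel is a flat family with fibers $F(L,M)$, and it defines the morphism.

Fix $F$ and let $L_0$ be the line bundle $\nu^*F/\text{torsion}$. An isomorphism $F\cong F(L,M)$ gives a nonzero map $L_0\to L$. Its divisor of zeros is at most $\Gamma$, because $F(L,M)$ contains $\nu_*L(-\Gamma)$. There are finitely many such divisors. Each of them determines $L$, it determines the map $F\to\nu_*L$ up to a scalar, and so it determines $M$.
\end{IEEEproof}

The next lemma is a case of the positivity of Schur classes of nef bundles \cite{FuLa2}. We include a direct proof, valid in every characteristic.

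\begin{lemma}\label{l:nef}
If $|\alpha|+i+j=\dim P$, then
\[
\int_P\sigma_\alpha(Q)\,c_1(Q)^i\,\theta^j\geq0.
\]
For $j=\tg$ this number is $\tg!\deg_\alpha\Sigma$.
\end{lemma}

\begin{IEEEproof}
The second assertion holds because $\theta^{\tg}$ is numerically $\tg!$ times a fiber of $\pi$.

For the first one, regard $J$ as an abelian variety and let $\Theta$ be a line bundle of class $\theta$. The tensor product of $\Theta^2$ with an algebraically trivial line bundle is a translate of $\Theta^2$. So it is globally generated and its $H^1$ vanishes \cite{MumfordAV}. Let $[N]$ be the multiplication by an integer $N\geq1$. The bundle $[N]^*\mathcal E$ is again an iterated extension of algebraically trivial line bundles. It follows that $[N]^*\mathcal E\otimes\Theta^2$ is globally generated.

Let $\pi_N:P_N\to J$ be the base change of $\pi$ by $[N]$, and let $q:P_N\to P$ be the projection, which is finite and flat of degree $N^{2\tg}$. Then $Q_N=q^*Q\otimes\pi_N^*\Theta^2$ is globally generated, and therefore
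\[
N^{-2\tg}\int_{P_N}\sigma_\alpha(Q_N)\,c_1(Q_N)^i\,(q^*\theta)^j\geq0.
\]
Now $q^*\theta$ is numerically equivalent to $N^2\pi_N^*\theta$. So the left side is a polynomial in $N^{-2}$ whose constant term is the number in the statement. It suffices to let $N$ tend to infinity.
\end{IEEEproof}

\subsection{The existence theorem}

\begin{theorem}\label{t:main}
Let $C$ be an integral projective curve of arithmetic genus $g$ over an algebraically closed field. Let $r\geq0$ and $d$ be integers with $g-d+r\geq0$ and
\[
\rho=g-(r+1)(g-d+r)\geq0.
\]
Then $\overline W^r_d(C)$ is nonempty and $\dim\overline W^r_d(C)\geq\rho$.
\end{theorem}

\begin{IEEEproof}
Put $a=r+1$ and $b=g-d+r$. The sheaves of degree $d$ have $\chi=a-b$, and $\overline W^r_d(C)$ consists of those with $h^0\geq a$ or, equivalently, $h^1\geq b$. If $b=0$ it contains all line bundles of degree $d$, and we are done. The duality $F\mapsto\mathcal H\mathit{om}(F,\omega_C)$ is an isomorphism $\overline J^d\to\overline J^{2g-2-d}$ that exchanges $h^0$ and $h^1$. So we may assume that $1\leq a\leq b$.

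Since $ab\leq g=\delta+\tg$, Lemma~\ref{l:nodes} provides a component $\Sigma\subseteq G_n$ and a partition, which we call $\alpha_0$. Construct $P$ as in Section~\ref{s:sheaves}, with $e=d+n-\delta$. Then $\dim P\geq g$. Let $W\subseteq P$ be the locus where $h^0(F(L,M))\geq a$. By Lemma~\ref{l:finite}, it suffices to prove that $W$ is nonempty of dimension at least $\dim P-ab$.

Choose a reduced divisor $\Gamma'$ on $\tC$ of large degree and disjoint from $\Gamma$. Let $\mathcal E_0$ and $\mathcal E_1$ be the direct images on $J$ of $\mathcal L(\Gamma')$ and of its restriction to $\Gamma'\times J$. They are vector bundles, and
\[
c(\mathcal E_1-\mathcal E_0)=e^\theta
\]
modulo numerical equivalence on $J$ \cite{KlLa2}, \cite[Example 14.4.5]{Fulton}. Restriction to $\Gamma'$ and $\Gamma$ gives a map of bundles
\[
\pi^*\mathcal E_0\to\pi^*\mathcal E_1\oplus Q
\]
whose kernel at $(L,M)$ is $H^0(F(L,M))$. The rank of the source minus the rank of the target is $a-b$. By the Thom-Porteous formula in the form of \cite[Theorem 14.4(a)]{Fulton}, the class
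\[
\sigma_{(b^a)}\big(c(Q)\,\pi^*c(\mathcal E_1-\mathcal E_0)\big)\cap[P]
\]
is represented by a cycle of dimension $\dim P-ab$ supported on $W$. So we only need to see that this class is nonzero.

By the projection formula, its intersection number with $(c_1(Q)+\theta)^{\dim P-ab}$ is
\[
\int_P\sigma_{(b^a)}\big(c(Q)e^\theta\big)\,\big(c_1(Q)+\theta\big)^{\dim P-ab}.
\]
Expand this using \eqref{eq:expansion} and the binomial theorem. By Lemma~\ref{l:nef}, all the terms are nonnegative. Since $ab-|\alpha_0|\leq\tg$ and $|\alpha_0|\leq\dim\Sigma$, one of the terms is a positive multiple of
\[
\int_P\sigma_{\alpha_0}(Q)\,c_1(Q)^{\dim\Sigma-|\alpha_0|}\,\theta^{\tg}=\tg!\deg_{\alpha_0}\Sigma>0.
\]
Hence the intersection number is positive.
\end{IEEEproof}

Let $d_r(C)$ be the least $d$ for which $\overline W^r_d(C)$ is nonempty, so that $d_1(C)$ is the gonality. The Clifford index is the least value of $\deg F-2h^0(F)+2$ among the torsion-free sheaves of rank one with $h^0(F)\geq2$ and $h^1(F)\geq2$.

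\begin{corollary}\label{c:gonality}
Every integral projective curve $C$ of arithmetic genus $g$ satisfies
\[
d_r(C)\leq g+r-\left\lfloor\frac g{r+1}\right\rfloor\quad\text{for all }r\geq1.
\]
In particular its gonality is at most $\lfloor(g+3)/2\rfloor$. If $g\geq4$, its Clifford index is at most $\lfloor(g-1)/2\rfloor$.
\end{corollary}

\begin{IEEEproof}
Apply Theorem~\ref{t:main} with $g-d+r=\lfloor g/(r+1)\rfloor$. For $r=1$ and $g\geq4$ the resulting sheaf has $h^0\geq2$ and $h^1\geq2$.
\end{IEEEproof}

\subsection{Sharpness of the bound}

Neither the condition $\rho\geq0$ nor the bound on the dimension can be improved in terms of $g$, $r$, and $d$, because both are sharp for general smooth curves \cite{GrHa}. Notice that Theorem~\ref{t:main} bounds the dimension of the largest component of $\overline W^r_d(C)$. We make no claim about the other components.

The sheaves in the theorem cannot be required to be limits of line bundles. Indeed, let $C$ be obtained from $\mathbb P^1$ by gluing $g+1$ points into a single one with independent tangent lines, where $g\geq1$. Then $R=k$ and $S=k^{g+1}$. The sheaves $F(\mathcal O(d),M)$ with $\dim M=1$ are parametrized by $\mathbb P^g$, and they include all line bundles of degree $d$. So they also include all their limits. If one of them has $h^0\geq2$, then $H^0(\mathcal O(d))\to k^{g+1}$ is not injective. Then $d>g$, this map is surjective, and the sheaf has $h^1=0$. Hence, for $r\geq1$ and $g-d+r\geq1$, the locus $\overline W^r_d(C)$ is disjoint from the closure of the Picard variety.

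\section{Examples and an application to numerical semigroups}

In the first two subsections we determine which case in the proof of Theorem~\ref{t:local} applies to the pair $R'\subseteq S'$ of Lemma~\ref{l:nodes}.

\subsection{A point with independent branches}

Suppose that the only singularity of $C$ consists of $m\geq2$ smooth branches with independent tangent lines, and that $g=ab$ with $2\leq a\leq b$. Then $R=k$, $S=k^m$, and $\eps=0$. The maximum of $\gamma(\fa)-(a-1)h(\fa)$ over the ideals of $S'$ is $\max\{0,m-a\}$. Also, $\dim Z_p(R',S'/R')\leq m+p-2$ for $p\geq1$, with equality for $p=1$. Therefore we are in
\[
\begin{array}{ll}
\text{Case 1}&\text{if }m\geq a+b,\\
\text{Case 2}&\text{if }b+2\leq m<a+b,\\
\text{Case 3}&\text{if }m\leq b+1.
\end{array}
\]
So the three cases occur as soon as $a\geq3$.

\subsection{Buchweitz's singularity}

The semigroup generated by $13,14,15,16,17,18,20,22,23$ has the sixteen gaps $1,\dots,12,19,21,24,25$. Its monomial singularity is not smoothable \cite{Buchweitz,Stevens}. Let $C$ be a curve having this as its only singularity, with $\tg$ even. Take $a=2$ and $b=8+\tg/2$, so that $\eps=0$.

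The maximum of $\gamma(\fa)-h(\fa)$ is $11$, and it comes from the twelve gaps below $\lambda_1=13$. So Case 1 applies for $\tg\leq6$. The kernel of $t^{13}$ on $S/R$ has dimension $12$, and hence $\dim Z_1(R',S'/R')\leq12$. So Case 3 applies for $\tg\geq8$. In both cases $C$ has a pencil of degree $9+\tg/2$, although it is not a limit of smooth curves.

\subsection{Feng-Rao numbers}

Let $\Lambda$ be a numerical semigroup of genus $g$. For $x\in\Lambda$ let $D(x)=\Lambda\cap(x-\Lambda)$ be its set of divisors. For $r\geq2$, the Feng-Rao number $E_r$ is the constant such that, for all large $x$, the least size of $D(x_1)\cup\dots\cup D(x_r)$ with $x\leq x_1<\dots<x_r$ is $x+1-2g+E_r$ \cite{FaMu}. Let $C_\Lambda$ be the projective curve obtained by adding a smooth point $\infty$ to $\operatorname{Spec}k[t^\lambda:\lambda\in\Lambda]$. Its arithmetic genus is $g$.

\begin{lemma}\label{l:fengrao}
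For $r\geq2$ we have $E_r=d_{r-1}(C_\Lambda)$.
\end{lemma}

\begin{IEEEproof}
Let $\mathcal I$ be the family of sets $I$ with $\Lambda\subseteq I\subseteq\mathbb Z$ and $I+\Lambda\subseteq I$, such that $I\setminus\Lambda$ is finite and $I$ has at least $r$ nonpositive elements. If $I\in\mathcal I$ and $x$ is at least twice the conductor, then $x-y\in I$ for every gap $y$. Hence
\[
\#\big(\Lambda\cap(x-I)\big)=x+1-2g+\#(I\setminus\Lambda).
\]
The union of the sets $D(x_j)$ is $\Lambda\cap(x_1-I)$ for $I=\bigcup_j(x_1-x_j+\Lambda)$, which lies in $\mathcal I$. Conversely, for any $I\in\mathcal I$ the set $\Lambda\cap(x-I)$ contains $D(x-z)$ for all $z\in I$ with $z\leq0$. Therefore $E_r$ is the minimum of $\#(I\setminus\Lambda)$ over $\mathcal I$.

For $I\in\mathcal I$, the monomials $t^z$ with $z\in I$ span a module. It extends to a sheaf that agrees with $\mathcal O$ at $\infty$, has degree $\#(I\setminus\Lambda)$, and has the sections $t^z$ with $z\in I$, $z\leq0$. So $d_{r-1}(C_\Lambda)\leq E_r$. Conversely, let $F$ have minimal degree subject to $h^0(F)\geq r$. By minimality some section generates $F$ at $\infty$, and we use it to embed $F$ in $k(t)$. The pole orders at $\infty$ of the sections of $F$ over $C_\Lambda\setminus\{\infty\}$ then form a set $I\in\mathcal I$. The Riemann-Roch theorem gives $\#(I\setminus\Lambda)=\deg F$.
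\end{IEEEproof}

Together with Corollary~\ref{c:gonality}, this gives a counterpart of the lower bounds in \cite{BLV}.

\begin{corollary}
Every numerical semigroup of genus $g$, whether or not it is a Weierstrass semigroup, satisfies
\[
E_r\leq g+r-1-\left\lfloor\frac gr\right\rfloor\quad\text{for all }r\geq2.
\]
\end{corollary}

\end{document}
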